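\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\title{Semisimplicity of Topological Field Theories\\ and Exotic Smooth Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Bord}{\mathbf{Bord}}
\newcommand{\Vect}{\mathbf{Vect}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
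\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\MT}{\operatorname{T}}

\begin{document}
\maketitle

\begin{abstract}
We prove that every oriented four-dimensional topological field theory valued in vector spaces over a field of characteristic zero is semisimple, without assuming that it is unitary or that it extends to surfaces.
Consequently no such theory distinguishes homeomorphic closed oriented smooth \(4\)-manifolds. This settles, in characteristic zero, the problem of whether such a theory can detect exotic smooth structure.
We deduce analogous results in all higher dimensions, and show that generic skein modules do not fit inside the state spaces of any of these theories.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

An oriented \(n\)-dimensional topological field theory over a field \(k\) is a symmetric monoidal functor
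\[
Z\colon \Bord_n \to \Vect_k .
\]
It assigns vector spaces to closed \((n-1)\)-manifolds, and to closed \(n\)-manifolds it assigns numbers which can be computed by cutting and pasting \cite{Ati}. Since the work of Crane and Frenkel \cite{CF}, one aim of quantum topology has been to build such a functor for \(n=4\) which, like the Donaldson and Seiberg--Witten invariants, distinguishes smooth structures on a fixed topological manifold.

Skein theory is a principal source of candidates. A ribbon fusion category gives the Crane--Yetter--Kauffman theory \cite{CKY, Walker}, whose vector spaces are skein modules. To a surface this theory assigns the skein category of Walker and Johnson-Freyd \cite{Walker, JF}, and Cooke \cite{Cooke} proved that skein categories satisfy excision and compute factorisation homology.

Reutter \cite{Reutter} found that this locality comes at a price. He calls a four-dimensional theory \emph{semisimple} if the two commutative algebras
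\[
Z(S^3) \quad \text{and} \quad Z(S^2 \times S^1)
\]
are semisimple. He proved that a semisimple theory cannot detect exotic smooth structure, and that a theory is semisimple if it is unitary or if it extends to surfaces with values in linear categories. What remained was the possibility of a theory which is neither unitary nor extended. Finding one that is sensitive to smooth structure is described in \cite{Reutter} as a major open problem, and it motivates the skein theories built from non-semisimple categories in \cite{CGHP, DH}.

Our main result is that in characteristic zero there is no such theory.\footnote{Proved as Theorem~\ref{thm:main} and Corollary~\ref{cor:exotic}.}

\begin{theorem}
\label{thm:intromain}
Let \(k\) be a field of characteristic zero. Every field theory \(Z\colon \Bord_4 \to \Vect_k\) is semisimple.
\end{theorem}

\begin{corollary}
Let \(Z\) be as above. If there is an orientation preserving homeomorphism between the closed oriented smooth \(4\)-manifolds \(X\) and \(X'\), then \(Z(X)=Z(X')\).
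\end{corollary}

\noindent
The corollary follows from the theorem by Reutter's argument. It extends his results and the earlier no-go theorem of Freedman, Kitaev, Nayak, Slingerland, Walker and Wang for unitary theories \cite{FKNSWW}. Theorem~\ref{thm:intromain} has no analogue in dimension two, where every commutative Frobenius algebra occurs as \(Z(S^1)\).

Our replacement for unitarity and excision is the fact that
\[
Z(Y \times S^1) = \dim Z(Y)
\]
is a non-negative integer. A connected sum with \(S^1 \times S^2\) can only increase this integer. On the other hand, two such connected sums remove every contribution of the non-semisimple part of the three-dimensional theory \(Z(\_ \times S^1)\). So the semisimple part, which we study in Section~\ref{sec:fieldtheories}, bounds the whole theory. In Section~\ref{sec:four} we apply this bound to torus bundles and prove\footnote{Proved as Theorem~\ref{thm:congruence}.}

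\begin{theorem}
\label{thm:introcong}
Let \(Z\) be as above. There is an integer \(r \geq 1\) such that the action of \(\SL_3(\ZZ)\) on \(Z(T^3)\) factors through \(\SL_3(\ZZ/r)\).
\end{theorem}

\noindent
Thus \(Z\) sees a torus surgery only modulo \(r\). We use this to compute the traces of a symmetry of prime order \(p \equiv 1 \pmod r\) of a connected sum of \(p-1\) copies of \(S^1 \times S^2\). If \(Z\) were not semisimple, these traces would force \((p-1)/p\) to be an algebraic integer. This last step is a topological version of McKay's proof of Cauchy's theorem \cite{McKay}, which was adapted to Hopf algebras in \cite{KSZ}.

In Section~\ref{sec:applications} we pass to higher dimensions.\footnote{Proved as Theorems~\ref{thm:higher} and~\ref{thm:stable}.}

\begin{theorem}
Let \(n \geq 4\) and let \(Z\colon \Bord_n \to \Vect_k\) be a field theory with \(k\) of characteristic zero. Then \(Z(S^{n-1})\) is semisimple. Moreover, \(Z\) takes the same value on two connected bordisms which become diffeomorphic after connected sum with the same finite collection of products \(S^a \times S^{n-a}\), \(0<a<n\).
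\end{theorem}

\noindent
Invariance under stable diffeomorphism was proved for semisimple theories in even dimensions by Reutter and Schommer-Pries \cite{RSP}. A no-go theorem of a different kind, for homotopy spheres of dimension \(4m-1\) which bound parallelisable manifolds, is due to Gripaios and Randal-Williams \cite{GRW}. We end by returning to skein theory: Theorem~\ref{thm:introcong} implies that the generic Kauffman bracket skein modules are too large to be subquotients of the state spaces of any field theory in characteristic zero.

All of these results concern theories which are defined on every oriented bordism and take values in ungraded vector spaces in characteristic zero. We make no claim about super vector spaces, positive characteristic, or partially defined theories such as Floer homology. For non-orientable \(4\)-manifolds homeomorphism does not imply stable diffeomorphism \cite{Kreck}, and we make no claim about them either; see \cite{Hohn} for a recent state sum which is sensitive to smooth structure.

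\section{Field Theories}
\label{sec:fieldtheories}

In this section we shall recall the algebras attached to a field theory and then prove a semisimplicity result in dimension three. Manifolds are smooth, compact and oriented, and diffeomorphisms preserve orientation. The field \(k\) has characteristic zero. Our results are unaffected by extension of scalars, so we assume that \(k\) is algebraically closed.

\subsection{Definition of a Field Theory}

\begin{defn}
Let \(\Bord_n\) be the category of closed \((n-1)\)-manifolds and diffeomorphism classes of bordisms, with disjoint union as monoidal product. An \emph{\(n\)-dimensional field theory} is a symmetric monoidal functor \(Z \colon \Bord_n \to \Vect_k\).
\end{defn}

Every object \(Y\) is dualisable, so \(Z(Y)\) is finite-dimensional. Mapping cylinders give a representation of \(\pi_0\Diff(Y)\) on \(Z(Y)\). The value of \(Z\) on a bordism glued together along \(Y\) depends on the gluing map only through this representation.

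If \(W\) is a bordism from \(Y\) to itself, then \(\Tr Z(W)\) is the value of \(Z\) on the closed manifold obtained by gluing the two ends of \(W\). In particular, writing \(\MT(f)\) for the mapping torus of \(f \in \Diff(Y)\),
\begin{equation}
\label{eq:trace}
Z(\MT(f)) = \Tr Z(f) \quad \text{and} \quad Z(Y \times S^1) = \dim Z(Y).
\end{equation}

\begin{defn}
The \emph{reduction} of \(Z\) along a closed \(\ell\)-manifold \(N\) is the \((n-\ell)\)-dimensional field theory \(Z(\_ \times N)\).
\end{defn}

We shall need two standard facts about traces in characteristic zero.

\begin{lem}
\label{lem:traces}
Let \(L\) be an endomorphism of a \(k\)-vector space of finite dimension \(d\).
\begin{enumerate}
\item If \(\Tr L^m = 0\) for all \(m \geq 1\), then \(L\) is nilpotent.
\item If \(\Tr L^m \in \ZZ\) for all \(m \geq 1\), then the eigenvalues of \(L\) are algebraic integers.
\end{enumerate}
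\end{lem}
\begin{proof}
The first statement follows from Newton's identities. In the second case these identities show that the characteristic polynomial of every power \(L^m\) has coefficients in \(\frac{1}{d!}\ZZ\). So an eigenvalue \(\lambda\) is algebraic, and \(d!\,\lambda^m\) is an algebraic integer for all \(m\). Hence \(\ZZ[\lambda]\) is a finitely generated abelian group.
\end{proof}

\subsection{Local Operators and the Handle Element}

\begin{defn}
Let \(n \geq 2\). The \emph{algebra of local operators} of an \(n\)-dimensional field theory is the commutative Frobenius algebra
\[
A(Z) := Z(S^{n-1}).
\]
Its product is given by a disc with two smaller discs removed, and its unit and its counit \(\varepsilon\) are given by discs. We write \(L_a\) for multiplication by \(a\).
\end{defn}

A closed connected \(n\)-manifold \(X\) defines an element \([X] \in A(Z)\), namely the value of \(Z\) on \(X\) with an open disc removed. We have
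\[
[X \# X'] = [X][X'] \quad \text{and} \quad \varepsilon([X]) = Z(X).
\]
If \(W\) is a connected bordism and \(a \in A(Z)\), we write \(Z(W;a)\) for the linear map obtained by removing a disc from the interior of \(W\) and feeding \(a\) into the new boundary sphere. This does not depend on the disc, and it satisfies \(Z(W;1)=Z(W)\) and \(Z(W\# X;a) = Z(W;[X]a)\).

\begin{defn}
The \emph{handle element} of \(Z\) is \(h := [S^1 \times S^{n-1}]\).
\end{defn}

Gluing the ends of a punctured cylinder gives
\begin{equation}
\label{eq:handle}
\varepsilon(ha) = \Tr L_a \quad \text{for all } a \in A(Z).
\end{equation}

\begin{defn}
A field theory is \emph{simple} if \(\dim A(Z) = 1\).
\end{defn}

\begin{lem}
\label{lem:handle}
\leavevmode
\begin{enumerate}
\item The algebra \(A(Z)\) is semisimple if and only if \(h\) is invertible.
\item If \(A(Z)\) is local and \(Z\) is not simple, then \(h^2=0\).
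\item If \(Z\) is simple, then \(Z(S^n) \neq 0\). Setting \(\theta := Z(S^n)^{-1}\), we have
\[
Z(X \# X') = \theta\, Z(X) Z(X') \quad \text{and} \quad Z\big(X \# (S^1 \times S^{n-1})\big) = \theta\, Z(X).
\]
\end{enumerate}
\end{lem}
\begin{proof}
If \(b\) is nilpotent, then \(\varepsilon(hba) = \Tr L_{ba} = 0\) for all \(a\), so \(hb=0\). Hence \(h\) annihilates the nilradical, which must vanish if \(h\) is invertible. Conversely, if \(A(Z)\) is semisimple then the form \(\Tr L_{ab} = \varepsilon(hab)\) is non-degenerate, so \(h\) is invertible.

In the second case \(h\) is not invertible, so it lies in the nilradical, which it annihilates. In the third case \(Z(S^n) = \varepsilon(1) \neq 0\) as \(\varepsilon\) is non-degenerate. Thus \([X] = \theta Z(X)\), and \(h = \theta\) by \eqref{eq:handle}.
\end{proof}

A punctured cylinder makes \(A(Z)\) act on \(Z(Y)\) for every connected \(Y\). The idempotents of \(A(Z)\) then split the theory.

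\begin{prop}[{\cite[Theorem~1]{Sawin}}]
\label{prop:sawin}
Write \(A(Z)\) as a product of local algebras \(A_j\). There are field theories \(Z_j\) with \(A(Z_j) = A_j\) such that
\[
Z(Y) = \bigoplus_j Z_j(Y) \quad \text{and} \quad Z(X) = \sum_j Z_j(X)
\]
for all connected closed manifolds \(Y\) and \(X\) of dimensions \(n-1\) and \(n\). The first decomposition is preserved by the diffeomorphisms of \(Y\).
\end{prop}

Finally we compare \(A(Z)\) with the local operators of a reduction.

\begin{lem}
\label{lem:embed}
Let \(m, \ell \geq 1\) with \(m+\ell = n-1\). Then \(A(Z)\) embeds as a subalgebra of \(A\big(Z(\_ \times S^\ell)\big) = Z(S^m \times S^\ell)\).
\end{lem}
\begin{proof}
Let \(\iota(a) := Z(\DD^{m+1} \times S^\ell; a)\). Then \(\iota(1)\) is the unit. Both \(\iota(a)\iota(b)\) and \(\iota(ab)\) are the value of the connected manifold \(\DD^{m+1} \times S^\ell\) with two discs labelled by \(a\) and \(b\), so \(\iota\) is a homomorphism. As
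\[
S^n = (\DD^{m+1} \times S^\ell) \cup (S^m \times \DD^{\ell+1}),
\]
a punctured copy of \(S^m \times \DD^{\ell+1}\) gives a left inverse of \(\iota\).
\end{proof}

\begin{defn}[{\cite{Reutter}}]
The \emph{fusion algebra} of a four-dimensional field theory \(Z\) is the algebra \(Z(S^2 \times S^1)\) of local operators of \(Z(\_ \times S^1)\). The theory is \emph{semisimple} if both \(A(Z)\) and the fusion algebra are semisimple.
\end{defn}

\subsection{Simple Three-Dimensional Field Theories}

Let \(\cD\) be a three-dimensional field theory.

\begin{defn}
The \emph{Verlinde algebra} \(V := \cD(S^1 \times S^1)\) is the algebra of local operators of the two-dimensional theory \(\cD(\_ \times S^1)\).
\end{defn}

A framed oriented knot \(K\) in a \(3\)-manifold \(M\) has a neighbourhood identified with \(\DD^2 \times S^1\). We \emph{label} \(K\) by \(b \in V\) by removing this neighbourhood and feeding \(b\) into the new boundary torus, and we write \(\cD(M; K(b))\) for the result. By the definition of \(V\),
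\begin{enumerate}
\item two parallel copies of \(K\) labelled by \(b\) and \(b'\) may be replaced by \(K(bb')\);
\item \(\varepsilon(b)\) is the value of \(S^2 \times S^1\) with a product-framed fibre \(\{\mathrm{pt}\} \times S^1\) labelled by \(b\).
\end{enumerate}
The connected sum formulae of Lemma~\ref{lem:handle} hold, with the same proof, for manifolds containing labelled knots.

\begin{defn}
The \emph{spin} of a manifold \(M\) with boundary is the closed manifold
\[
\Sp(M) := (M \times S^1) \cup (\partial M \times \DD^2) = \partial(M \times \DD^2).
\]
\end{defn}

\begin{ex}
\label{ex:spin}
Let \(F\) be a connected surface with non-empty boundary. Then \(F \times \DD^2\) is a \(1\)-handlebody, so \(\Sp(F)\) is the connected sum of \(b_1(F)\) copies of \(S^1 \times S^2\). A properly embedded arc in \(F\) spins to a \(2\)-sphere, and cutting \(F\) along the arc corresponds to surgery on this sphere.
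\end{ex}

For theories which extend to \(1\)-manifolds, the next result follows from the semisimplicity of the category attached to the circle \cite{BDSV}. We need it without that hypothesis.

\begin{prop}
\label{prop:three}
If \(\cD\) is simple, then \(V\) is semisimple and every Dehn twist of the torus acts diagonalisably on \(V\).
\end{prop}
\begin{proof}
Let \(b \in V\) be nilpotent. We shall show that \(\varepsilon(b)=0\). As the nilradical is an ideal and the form \(\varepsilon(ab)\) is non-degenerate, this proves that the nilradical is zero.

Let \(F\) be a torus with an open disc removed, so that the handle element of \(V\) is \(h_V = \cD(F \times S^1)\). Choose a non-separating simple closed curve \(\gamma \subset F = F \times \{1\}\), framed by \(F\), and set
\[
c := \cD\big(F \times S^1; \gamma(b)\big) \in V.
\]

\paragraph{The element \(c\) is nilpotent.}
Let \(m \geq 1\) and let \(\Sigma\) be the closed surface of genus \(m+1\). By \eqref{eq:handle},
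\[
\Tr L_c^m = \varepsilon(h_V c^m) = \cD\big(\Sigma \times S^1; \gamma_1(b), \dots, \gamma_m(b)\big),
\]
where the \(\gamma_i\) are disjoint curves in \(\Sigma \times \{1\}\). The right hand side is the trace of \(O_1(b) \cdots O_m(b)\) on \(\cD(\Sigma)\), where
\[
O_i(b) := \cD\big(\Sigma \times [0,1]; \gamma_i(b)\big).
\]
These operators commute because the curves are disjoint. Stacked copies of \(\gamma_i\) are parallel, so \(O_i(b)^d = O_i(b^d)\) and each \(O_i(b)\) is nilpotent. Hence \(\Tr L_c^m = 0\) for all \(m \geq 1\), and \(c\) is nilpotent by Lemma~\ref{lem:traces}.

\paragraph{Evaluation on the unknot.}
Let \(U \subset S^3\) be the \(0\)-framed unknot, let \(\theta = \cD(S^3)^{-1}\), and define
\[
u(a) := \theta\, \cD(S^3; U(a)).
\]
Two parallel copies of \(U\) form a split link, so Lemma~\ref{lem:handle} gives \(u(aa') = u(a)u(a')\). Therefore \(u(c) = 0\).

On the other hand, the exterior of \(U\) is a solid torus in which the longitude of \(U\) bounds a disc. Gluing it to \(F \times S^1\) gives \(\Sp(F)\). There is an arc in \(F\), disjoint from \(\gamma\), which cuts \(F\) into an annulus with core \(\gamma\). The spin of this annulus is \(S^2 \times S^1\), and in it \(\gamma\) is a product-framed fibre. By Example~\ref{ex:spin}, \(\Sp(F)\) is the connected sum of this manifold with \(S^1 \times S^2\), formed away from \(\gamma\). So
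\[
0 = u(c) = \theta\, \cD\big(\Sp(F); \gamma(b)\big) = \theta^2 \varepsilon(b),
\]
and \(V\) is semisimple.

\paragraph{Dehn twists.}
Write \(S^1\) additively and let \(t(x,z) = (x, z+x)\). Let \(P\) be the pair of pants. Choose a map \(w \colon P \to S^1\) which is the identity on the first incoming circle and on the outgoing circle, and is zero on the second incoming circle. The diffeomorphism \((x,z) \mapsto (x, z+w(x))\) of \(P \times S^1\) shows that
\[
\cD(t)(aa') = \cD(t)(a)\, a'.
\]
So \(\cD(t)\) is multiplication by an element of the semisimple commutative algebra \(V\), and hence is diagonalisable. Every Dehn twist about an essential curve is conjugate to \(t^{\pm 1}\).
\end{proof}

\section{Semisimplicity in Dimension Four}
\label{sec:four}

In this section we shall prove Theorems~\ref{thm:intromain} and~\ref{thm:introcong}. Fix a four-dimensional field theory \(Z\), and write
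\[
\cD := Z(\_ \times S^1), \qquad B := A(\cD) = Z(S^2 \times S^1).
\]
From now on \(\varepsilon\) and \(h\) are the counit and the handle element of the fusion algebra \(B\). Decompose \(\cD\) into theories \(\cD_j\) as in Proposition~\ref{prop:sawin}. Let \(J\) be the set of \(j\) for which \(\cD_j\) is simple, and put \(\theta_j := \cD_j(S^3)^{-1}\) for \(j \in J\).

\subsection{A Bound on Dimensions}

\begin{lem}
\label{lem:bound}
For every closed connected \(3\)-manifold \(Y\), the sum \(\sum_{j \in J} \theta_j^2\, \cD_j(Y)\) is an integer, and
\[
0 \leq \cD(Y) \leq \sum_{j \in J} \theta_j^2\, \cD_j(Y).
\]
\end{lem}
\begin{proof}
Let \(Y' := Y \# (S^1 \times S^2) \# (S^1 \times S^2)\). Attaching two \(1\)-handles gives a bordism from \(Y\) to \(Y'\). Attaching two cancelling \(2\)-handles gives a bordism back to \(Y\), and the composite is the identity of \(Y\). So \(Z(Y)\) is a retract of \(Z(Y')\), and by \eqref{eq:trace}
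\[
\cD(Y) = \dim Z(Y) \leq \dim Z(Y') = \sum_j \cD_j(Y').
\]
By Lemma~\ref{lem:handle}, \(\cD_j(Y') = \theta_j^2\, \cD_j(Y)\) if \(j \in J\). If \(j \notin J\), then the square of the handle element of \(\cD_j\) is zero, so \(\cD_j(Y') = 0\).
\end{proof}

\subsection{The Action of \texorpdfstring{\(\SL_3(\ZZ)\)}{SL3(Z)}}

For \(i \neq j\), let \(e_{ij} \in \SL_3(\ZZ)\) be the elementary matrix with a \(1\) in position \((i,j)\). These matrices are all conjugate. The following lemma is a piece of the superrigidity of \(\SL_3(\ZZ)\), and its proof follows Steinberg \cite{Steinberg}.

\begin{lem}
\label{lem:steinberg}
Let \(\rho\) be a finite-dimensional representation of \(\SL_3(\ZZ)\) over \(k\). There is an integer \(r \geq 1\) such that every \(\rho(e_{ij})^r\) is unipotent. Put \(N_{ij} := r^{-1}\log \rho(e_{ij})^r\). If \(\Tr(N_{12}N_{21}) = 0\), then \(\rho(e_{ij})^r = 1\) for all \(i \neq j\).
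\end{lem}
\begin{proof}
The matrix \(e_{13}\) is the commutator of \(e_{12}\) and \(e_{23}\), and it commutes with both. So \(\rho(e_{13})\) has determinant \(1\) on each of its generalised eigenspaces, and its eigenvalues are roots of unity. This gives \(r\).

For \(a \in r\ZZ\) we have \(\rho(e_{ij}^a) = \exp(aN_{ij})\). Let \(i,j,l\) be distinct. Apply \(\rho\) to the relation
\[
e_{ij}^a\, e_{jl}^b\, e_{ij}^{-a}\, e_{jl}^{-b} = e_{il}^{ab}, \qquad a,b \in r\ZZ.
\]
Both sides are then polynomial in \(a\) and \(b\), and comparing the coefficients of \(ab\) gives \([N_{ij},N_{jl}] = N_{il}\). Also \([N_{ij},N_{il}] = [N_{ij},N_{lj}] = 0\), since the corresponding matrices commute.

Put \(H := [N_{12},N_{21}]\). The Jacobi identity gives
\[
[H,N_{13}] = [N_{12},N_{23}] = N_{13} \quad \text{and} \quad [H,N_{32}] = [N_{31},N_{12}] = N_{32}.
\]
As \(N_{12} = [N_{13},N_{32}]\), it follows that \([H,N_{12}] = 2N_{12}\). Exchanging the indices \(1\) and \(2\) gives \([H,N_{21}] = -2N_{21}\). Thus we have a representation of \(\mathfrak{sl}_2\), and \(H\) is diagonalisable with integer eigenvalues. Finally
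\[
\Tr H^2 = \Tr\big([H,N_{12}]N_{21}\big) = 2\Tr(N_{12}N_{21}).
\]
If this vanishes then \(H=0\), so \(N_{12}=0\), and by conjugation every \(N_{ij}\) is zero.
\end{proof}

\begin{thm}[{\cite{Mennicke}}]
\label{thm:mennicke}
The normal closure of \(e_{12}^r\) in \(\SL_3(\ZZ)\) is the kernel of \(\SL_3(\ZZ) \to \SL_3(\ZZ/r)\).
\end{thm}

\begin{thm}
\label{thm:congruence}
There is an integer \(r \geq 1\) such that the action of \(\SL_3(\ZZ)\) on \(Z(T^3)\) factors through \(\SL_3(\ZZ/r)\).
\end{thm}
\begin{proof}
Take \(r\) and \(N_{ij}\) as in Lemma~\ref{lem:steinberg}. Write \(T^3 = T^2 \times S^1\), so that \(Z(T^3) = \cD(T^2)\) and \(e_{12}\), \(e_{21}\) act as Dehn twists of \(T^2\). For \(a,b \in r\ZZ\), let \(Y_{a,b}\) be the torus bundle with monodromy \(e_{12}^a e_{21}^b\). By \eqref{eq:trace},
\begin{equation}
\label{eq:poly}
\cD(Y_{a,b}) = \Tr\big(\exp(aN_{12})\exp(bN_{21})\big).
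\end{equation}

Let \(j \in J\). On \(\cD_j(T^2)\) the operators \(e_{12}^r\) and \(e_{21}^r\) are unipotent, and they are diagonalisable by Proposition~\ref{prop:three}. So they act as the identity, and \(\cD_j(Y_{a,b}) = \dim \cD_j(T^2)\). Lemma~\ref{lem:bound} now gives
\[
0 \leq \cD(Y_{a,b}) \leq \sum_{j \in J} \theta_j^2 \dim \cD_j(T^2).
\]
The bound does not depend on \(a\) and \(b\), and \(\cD(Y_{a,b})\) is an integer. Hence the polynomial \eqref{eq:poly} takes finitely many values on \(r\ZZ \times r\ZZ\), and so it is constant. Its coefficient of \(ab\) is \(\Tr(N_{12}N_{21})\), which therefore vanishes. By Lemma~\ref{lem:steinberg}, \(e_{12}^r\) acts trivially on \(Z(T^3)\), and we conclude by Theorem~\ref{thm:mennicke}.
\end{proof}

\subsection{Characters of Diffeomorphisms}

Let \(Y\) be a closed connected \(3\)-manifold, and fix a ball \(\DD^3 \subset Y\) with centre \(y\). Let \(\Gamma(Y)\) be the group of isotopy classes of diffeomorphisms which fix this ball pointwise.

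\begin{defn}
The \emph{character} of \(f \in \Gamma(Y)\) is
\[
\ch(f) := Z\big(\MT(f) \setminus \operatorname{int}(\DD^3 \times S^1)\big) \in B .
\]
\end{defn}

\begin{ex}
\label{ex:identity}
The character of the identity is the element \([Y]\) of \(B = A(\cD)\). If \(Y\) is the connected sum of \(d\) copies of \(S^1 \times S^2\), this is \(h^d\).
\end{ex}

\begin{lem}
\label{lem:integral}
Let \(G\) be a finite group with a homomorphism \(G \to \Gamma(Y)\), and put
\[
x := \frac{1}{|G|}\sum_{g \in G} \ch(g) \in B.
\]
Then every eigenvalue of \(L_x\) is an algebraic integer.
\end{lem}
\begin{proof}
Let \(m \geq 1\). Form \(Y_m := (S^1 \times S^2) \# Y \# \dots \# Y\) by removing \(m\) disjoint balls from \(S^1 \times S^2\) and gluing in \(m\) copies of \(Y \setminus \operatorname{int}\DD^3\). Acting on the copies separately gives a homomorphism \(G^m \to \pi_0\Diff(Y_m)\).

The mapping torus of \((g_1, \dots, g_m)\) is obtained from \((S^1 \times S^2) \times S^1\) by replacing \(m\) copies of \(\DD^3 \times S^1\) with the manifolds defining \(\ch(g_1), \dots, \ch(g_m)\). So the trace of \((g_1, \dots, g_m)\) on \(Z(Y_m)\) is \(\varepsilon\big(h \ch(g_1) \cdots \ch(g_m)\big)\). Averaging over \(G^m\) and using \eqref{eq:handle}, we get
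\[
\Tr L_x^m = \varepsilon(hx^m) = \dim Z(Y_m)^{G^m} \in \ZZ .
\]
Now apply Lemma~\ref{lem:traces}.
\end{proof}

\begin{rmk}
\label{rmk:lift}
Let \(\Diff(Y,y)\) be the group of diffeomorphisms fixing \(y\). Taking the derivative at \(y\) gives an exact sequence
\[
\ZZ/2 = \pi_1\GL_3^+(\mathbb{R}) \to \Gamma(Y) \to \pi_0\Diff(Y,y) \to 1 .
\]
Suppose that \(\sigma \in \Diff(Y,y)\) has od d order \(p\). For any lift \(\tilde\sigma \in \Gamma(Y)\), the element \(\tilde\sigma^{p+1}\) is a lift of \(\sigma\) whose order divides \(p\). So the action of \(\langle \sigma \rangle\) lifts to a homomorphism \(\ZZ/p \to \Gamma(Y)\). The character of a lift of \(g \in \langle\sigma\rangle\) is the value of \(Z\) on the exterior of the circle \(\{y\} \times S^1\) in \(\MT(g)\), with the boundary parametrised by some framing of this circle.
\end{rmk}

\subsection{Proof of Semisimplicity}

Let \(r\) be as in Theorem~\ref{thm:congruence}. By Dirichlet's theorem there is an odd prime \(p \equiv 1 \pmod r\). Let \(F\) be the sphere \(S^2\) with \(p\) open discs removed, the discs being equally spaced along the equator. Rotation through \(2\pi/p\) is a diffeomorphism \(\sigma\) of \(F\) which fixes the two poles \(y_\pm\). It induces a diffeomorphism, also denoted \(\sigma\), of
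\[
Y := \Sp(F) \cong \#^{p-1}(S^1 \times S^2).
\]
This has order \(p\) and fixes the point \(y := (y_+,1) \in F \times S^1\). We lift the action to a homomorphism \(\ZZ/p \to \Gamma(Y)\) as in Remark~\ref{rmk:lift}.

\begin{lem}
\label{lem:rotation}
If \(g \in \ZZ/p\) is not the identity, then \(\ch(g) = 1\).
\end{lem}
\begin{proof}
Let \(M\) be the mapping torus of \(g\) acting on \(F\). The mapping torus of \(g\) acting on \(Y\) is \(\Sp(M)\).

Remove small invariant discs about the two poles from \(F\). As \(p\) is prime, \(g\) generates \(\ZZ/p\). This group acts freely on what remains of \(F\), and the quotient is a pair of pants \(P\). Therefore
\[
M = (P \times S^1) \cup V_+ \cup V_- ,
\]
where the solid tori \(V_\pm\) are the mapping tori of the two small discs. The meridian of \(V_\pm\) covers a boundary circle of \(P\) exactly \(p\) times. Use a basis (meridian, longitude) for \(\partial V_\pm\) and a basis (boundary circle of \(P\), fibre) for the torus to which it is glued. For suitable signs, the gluing map is a matrix
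\[
\phi_\pm = \begin{pmatrix} p & b_\pm \\ s_\pm & d_\pm \end{pmatrix} \in \SL_2(\ZZ).
\]
Since \(p \equiv 1 \pmod r\) and \(pd_\pm - b_\pm s_\pm = 1\), this is congruent modulo \(r\) to
\[
\phi'_\pm := \begin{pmatrix} 1 & b_\pm \\ s_\pm & 1 + b_\pm s_\pm \end{pmatrix} \in \SL_2(\ZZ).
\]
Let \(M'\) be obtained by gluing with \(\phi'_\pm\) in place of \(\phi_\pm\). The circle fibration of \(P \times S^1\) now extends over \(V_\pm\) without singular fibres. So \(M'\) is a circle bundle over a disc. That is, \(M' \cong \DD^2 \times S^1\), and the core \(C\) of \(V_+\) is a fibre.

By Remark~\ref{rmk:lift}, \(\ch(g)\) is the value of \(Z\) on the complement in \(\Sp(M)\) of a tubular neighbourhood of \(C \times \{1\}\). We may take this neighbourhood to lie in the interior of \(V_+ \times S^1\). The corresponding complement in \(\Sp(M')\) is built from the same pieces. Only the gluing maps along the two \(3\)-tori \(\partial V_\pm \times S^1\) have changed, and they have changed by elements of \(\SL_3(\ZZ)\) which are trivial modulo \(r\). By Theorem~\ref{thm:congruence}, the two complements have the same value under \(Z\).

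Finally
\[
\Sp(M') \cong \partial(\DD^2 \times S^1 \times \DD^2) = S^3 \times S^1,
\]
and \(C \times \{1\}\) corresponds to a circle \(\{\mathrm{pt}\} \times S^1\). Its exterior is \(\DD^3 \times S^1\). The framing and the direction of the circle do not matter. Indeed, up to isotopy, changing them alters the boundary parametrisation by a map \((v,t) \mapsto (R(t)v, \pm t)\) with \(R(t) \in \mathrm{O}(3)\), and such a map extends over \(\DD^3 \times S^1\). So \(\ch(g)\) is the unit of \(B\).
\end{proof}

\begin{thm}
\label{thm:main}
Every four-dimensional field theory over a field of characteristic zero is semisimple.
\end{thm}
\begin{proof}
By Example~\ref{ex:identity} and Lemma~\ref{lem:rotation},
\[
x = \frac{1}{p}\sum_{g \in \ZZ/p} \ch(g) = \frac{h^{p-1} + (p-1)}{p}.
\]
If \(h\) were not invertible, then \(L_h\) would have the eigenvalue \(0\), and \(L_x\) would have the eigenvalue \((p-1)/p\). This contradicts Lemma~\ref{lem:integral}. So \(h\) is invertible, and the fusion algebra \(B\) is semisimple by Lemma~\ref{lem:handle}.

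By Lemma~\ref{lem:embed}, \(A(Z)\) is a subalgebra of \(B\). It therefore has no non-zero nilpotent elements, and so it is semisimple too.
\end{proof}

\begin{ex}
For the untwisted gauge theory of a finite group \(G\), the algebra \(B\) consists of the class functions on \(G\), and \(h(t)\) is the order of the centraliser of \(t\). The character of \(\sigma\) at \(t\) counts the solutions \(z \in G\) of \(z^p = t^p\), and there is just one solution when \(p \equiv 1 \pmod{|G|}\). In this case the integrality of \(x\) is Fermat's little theorem.
\end{ex}

\begin{rmk}
The proof of Lemma~\ref{lem:bound} compares dimensions as integers, and Lemma~\ref{lem:integral} uses that a trace determines a rank. Neither step is available for super vector spaces or in positive characteristic.
\end{rmk}

\section{Exotic Smooth Structures}
\label{sec:applications}

In this final section we shall extend Theorem~\ref{thm:main} to higher dimensions and draw its topological consequences.

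\subsection{Higher Dimensions}

\begin{thm}
\label{thm:higher}
If \(Z\) is a field theory of dimension \(n \geq 4\), then \(Z(S^{n-1})\) is semisimple.
\end{thm}
\begin{proof}
The case \(n=4\) is part of Theorem~\ref{thm:main}. If \(n \geq 5\), then Lemma~\ref{lem:embed} embeds \(A(Z)\) in the algebra of local operators of the four-dimensional theory \(Z(\_ \times S^{n-4})\), which is semisimple.
\end{proof}

\subsection{Stable Diffeomorphism}

For \(n=4\), the passage from semisimplicity to the next theorem is due to Reutter \cite{Reutter}; see \cite{RSP} for even \(n\). We give the argument for all \(n \geq 4\).

\begin{thm}
\label{thm:stable}
Let \(Z\) be a field theory of dimension \(n \geq 4\).
\begin{enumerate}
\item For \(0<a<n\), the element \([S^a \times S^{n-a}]\) of \(A(Z)\) is invertible.
\item Let \(X\) be a connected sum of such products of spheres, and let \(W\) and \(W'\) be connected bordisms with the same source and target. If \(W \# X\) and \(W' \# X\) are diffeomorphic as bordisms, then \(Z(W) = Z(W')\).
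\end{enumerate}
\end{thm}
\begin{proof}
Put \(m := \max(a, n-a)\) and \(\ell := n-1-m\). If \(\ell = 0\), then the element in question is the handle element of \(Z\), which is invertible by Theorem~\ref{thm:higher} and Lemma~\ref{lem:handle}.

Suppose that \(\ell \geq 1\), and let \(A'\) be the algebra of local operators of the \((m+1)\)-dimensional theory \(Z(\_ \times S^\ell)\). If \(m \geq 3\), then \(A'\) is semisimple by Theorem~\ref{thm:higher}. Otherwise \((n,m) = (4,2)\) and \(A'\) is the fusion algebra, which is semisimple by Theorem~\ref{thm:main}. In either case the handle element \(h'\) of \(A'\) is invertible.

The complement of the standard \(\DD^{m+1} \times S^\ell\) in the interior of \(\DD^n\) defines a linear map \(u \colon A' \to A(Z)\) with \(u(1)=1\). Two parallel copies of the standard \(S^\ell\) lie in parallel hyperplanes, so they form a split link and \(u\) is multiplicative. Hence \(u(h')\) is invertible.

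Let \(Q\) be \(S^1 \times S^m\) with an open disc removed. Then \(h' = Z(Q \times S^\ell)\), and so
\[
u(h') = \big[(Q \times S^\ell) \cup (S^m \times \DD^{\ell+1})\big] = \big[\partial(Q \times \DD^{\ell+1})\big].
\]
The manifold \(Q\) is a disc with one \(1\)-handle and one \(m\)-handle, each attached in the standard way. In \(Q \times \DD^{\ell+1}\) the \(m\)-handle is attached along a sphere of codimension at least three, so the feet of the \(1\)-handle can be moved together into a small ball. Therefore
\[
\partial(Q \times \DD^{\ell+1}) \cong (S^1 \times S^{n-1}) \# (S^m \times S^{n-m}).
\]
Thus \(h\,[S^m \times S^{n-m}]\) is invertible, where \(h\) now denotes the handle element of \(Z\). This proves the first statement.

For the second statement, \([X]\) is invertible, so
\[
Z(W) = Z\big(W \# X; [X]^{-1}\big) = Z\big(W' \# X; [X]^{-1}\big) = Z(W'). \qedhere
\]
\end{proof}

\begin{cor}
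\label{cor:exotic}
Let \(Z\) be a four-dimensional field theory over a field of characteristic zero, and let \(X\) and \(X'\) be closed oriented smooth \(4\)-manifolds.
\begin{enumerate}
\item If there is an orientation preserving homeomorphism \(X \to X'\), then \(Z(X) = Z(X')\).
\item If \(X\) is simply connected, then \(Z(X)\) depends only on the rank, signature and parity of the intersection form of \(X\).
\end{enumerate}
\end{cor}
\begin{proof}
We may assume that the manifolds are connected. By Gompf's theorem \cite{Gompf}, two smooth structures on a compact oriented \(4\)-manifold become diffeomorphic after connected sum with sufficiently many copies of \(S^2 \times S^2\). So the first statement follows from Theorem~\ref{thm:stable}.

Two simply connected manifolds with the same rank, signature and parity have isomorphic indefinite intersection forms after one connected sum with \(S^2 \times S^2\). By Wall's theorem \cite{Wall}, they become diffeomorphic after further such sums, and Theorem~\ref{thm:stable} applies again.
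\end{proof}

\subsection{Generic Skein Modules are Not State Spaces}

The skein module of a closed \(3\)-manifold for a quantum group with generic parameter is finite-dimensional \cite{GJS}, which makes it a natural candidate for the state space of a four-dimensional theory. It has been observed that its dimensions do not behave like those of a field theory; see \cite{Pei}. We finish by showing that enlarging these spaces does not help.

\begin{cor}
Let \(Z\) be a four-dimensional field theory over a field of characteristic zero. Then \(\dim Z(L(p,q))\) is bounded independently of \(p\) and \(q\). In particular, for all large \(p\) it is smaller than the dimension of the generic Kauffman bracket skein module of \(L(p,q)\).
\end{cor}
\begin{proof}
The manifold \(L(p,q) \times S^1\) consists of two copies of \(\DD^2 \times T^2\) glued along \(T^3\). By Theorem~\ref{thm:congruence}, \(\dim Z(L(p,q)) = Z(L(p,q) \times S^1)\) depends only on the gluing matrix modulo \(r\), so it takes finitely many values. The skein module of \(L(p,q)\) has dimension \(\lfloor p/2 \rfloor + 1\) by \cite{HP}.
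\end{proof}

\end{document}
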